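\documentclass[11pt,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\cn}{div}
\DeclareMathOperator{\RE}{Re}
\def\xR{\mathbf{R}}
\def\mez{\frac12}
\def\eps{\varepsilon}
\def\he{\hat\varepsilon}
\def\les{\lesssim}
\def\lea{\lessapprox}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cX{\mathcal{X}}
\def\fg{\mathfrak{g}}
\def\fm{\mathfrak{m}}
\def\fd{\mathfrak{d}}
\def\uZ{\underline{Z}}
\def\up{\underline{p}}
\def\uo{\underline{\omega}}
\def\nn#1{[\![#1]\!]}
\numberwithin{equation}{section}

\title[Large gravity waves near the scaling threshold]
{The Cauchy problem for large gravity water waves near the scaling threshold}
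\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study gravity water waves with a free surface of dimension $d\ge2$, for data
of any size and over an arbitrary bottom. For $d\ge3$ we prove local
well-posedness in every Sobolev space above scaling. For $d=2$ we prove it
as soon as the regularity exceeds scaling by more than
$(\sqrt{89}-9)/8\approx0.054$ derivatives. This is below the value $1/12$
known for small data in infinite depth. The proof combines a local form of
Green's identity, normal forms with pointwise error bounds, and a Morawetz
inequality for pairs of nearby wave packets.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about irrotational gravity water waves without surface tension.
We ask how rough the initial data can be when nothing is assumed on their size
or on the shape of the bottom.

Regularity is measured by the index $s$ for which the elevation of the surface
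belongs to $H^{s+\mez}(\xR^d)$ and the trace of the velocity belongs to
$H^s(\xR^d)$. The scaling of the equations singles out the value
$$
s_c=\frac{d+1}{2},
$$
below which the slope of the surface need not be bounded.

For smooth data of any size the Cauchy problem was solved by
Wu~\cite{Wu97,Wu99}, and by Lannes~\cite{Lannes} in the presence of a bottom.
Alazard, Burq and Zuily~\cite{ABZ} proved well-posedness for $s>s_c+\mez$,
which corresponds to Lipschitz velocities, with no condition on the bottom.
For $d\ge2$, Strichartz estimates lowered the threshold to $s_c+\frac5{12}$
in~\cite{ABZ2}, and then to $s_c+\frac3{10}$ in the work of Ai~\cite{Ai}. For
$d=1$, Ai, Ifrim and Tataru~\cite{AIT} reached $s_c+\frac14$, under a scale
invariant smallness condition, by means of their balanced energy estimates.

The closest result is the recent theorem of Ifrim, Pineau and
Tataru~\cite{IPT}. It concerns infinite depth and data which are small in a
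critical Besov space. It gives local, and in fact global, well-posedness for
$s\ge s_c+\frac1{12}$ if $d=2$, for $s>s_c$ if $d=3$, and in the critical
Besov space if $d\ge4$.

We go beyond these results in two ways. For $d\ge3$ we cover the whole range
$s>s_c$ for large data and general bottoms. In the physical case $d=2$ we go
below $s_c+\frac1{12}$, which is new even for small data in infinite depth.

\subsection{Assumptions on the domain}
The setting is that of~\cite{ABZ}. A connected open set
$\mathcal O\subset\xR^d\times\xR$ is given, and the fluid occupies
$\Omega(t)=\{(x,y)\in\mathcal O: y<\eta(t,x)\}$. The only requirement is that
the free surface $\Sigma=\{y=\eta\}$ stays away from $\partial\mathcal O$: for
some $h>0$,
\begin{equation}\label{depth}
\{(x,y): |y-\eta(x)|<h\}\subset\mathcal O .
\end{equation}
The case $\mathcal O=\xR^{d+1}$ is allowed.

\subsection{The equations}
Put $\zeta=\nabla\eta$, $N=(-\zeta,1)$ and
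$\partial_NH=N\cdot\nabla_{x,y}H|_\Sigma$. The \emph{extension} of
$\psi\in H^\mez(\xR^d)$ is the variational solution $\phi$ of
$\Delta_{x,y}\phi=0$ in $\Omega$, $\phi|_\Sigma=\psi$, with the homogeneous
Neumann condition on the bottom. The Dirichlet--Neumann operator is
$G(\eta)\psi=\partial_N\phi$. With $g>0$, the water waves system is
\begin{equation}\label{WW}
\partial_t\eta=G(\eta)\psi,\qquad
\partial_t\psi+g\eta+\mez|\nabla\psi|^2
-\frac{(\zeta\cdot\nabla\psi+G(\eta)\psi)^2}{2|N|^2}=0 .
\end{equation}
The trace $v=(V,B)$ of the velocity $\nabla_{x,y}\phi$ is given by
$$
B=|N|^{-2}\big(\zeta\cdot\nabla\psi+G(\eta)\psi\big),\qquad V=\nabla\psi-B\zeta .
$$
We write $D_t=\partial_t+V\cdot\nabla$. By the chain rule, the components of
$\Gamma_v=(\Gamma_V,\Gamma_B)=\partial_N\nabla_{x,y}\phi$ are
\begin{equation}\label{Gv}
\Gamma_{V_j}=\partial_jB-\zeta\cdot\partial_jV+\zeta_j\cn V,\qquad
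\Gamma_B=-\cn V .
\end{equation}

\subsection{The Taylor condition}
The function $\partial_t\phi$ is the extension of $-g\eta-\mez|v|^2$, and the
pressure is $P=-\partial_t\phi-\mez|\nabla_{x,y}\phi|^2-gy$. Hence the Taylor
coefficient $a=-\partial_yP|_\Sigma$ is determined by $(\eta,\psi)$ through
\begin{equation}\label{defa}
b:=a|N|^2=g+v\cdot\Gamma_v-G(\eta)\Big(g\eta+\mez|v|^2\Big).
\end{equation}
We take this as the definition of $a$ for rough data. We shall see that $a$ is
a continuous function. As in~\cite{ABZ}, we assume that it is initially bounded
from below by a positive constant.

\subsection{Main result}
For $s>s_c$, let $\cX^s$ be the set of pairs $(\eta,\psi)$ such that
\eqref{depth} holds for some $h>0$ and
$$
(\eta,\psi,V,B)\in H^{s+\mez}\times H^{s+\mez}\times H^s\times H^s .
$$
Norms and distances in $\cX^s$ are those of these quadruples. A pair is
\emph{smooth} if $\eta,\psi\in H^\infty$. Smooth pairs are dense in $\cX^s$
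(Lemma~\ref{chart}). Set
$$
\delta_2=\frac{\sqrt{89}-9}{8}=0.0542\ldots,\qquad \delta_d=0\quad\text{for }d\ge3 .
$$

\begin{theo}\label{main}
Let $d\ge2$ and $s>s_c+\delta_d$. Let $(\eta_0,\psi_0)\in\cX^s$ satisfy
\eqref{depth} and $a_0\ge a_*>0$. There exist $T>0$, depending on the datum
only through its norm, $h$ and $a_*$, a neighborhood $\mathcal U$ of
$(\eta_0,\psi_0)$ in $\cX^s$, and a unique continuous map
$\mathcal U\to C^0([0,T];\cX^s)$ with the following properties.
\begin{enumerate}
\item The image of a datum solves \eqref{WW} with this datum. It satisfies
$a\ge a_*/2$, and \eqref{depth} with $h/2$ in place of $h$.
\item If the datum belongs to $\cX^r$ with $r>s$, then the solution belongs to
$C^0([0,T];\cX^r)$.
\item The map is Lipschitz from $\mathcal U$ to $C^0([0,T];L^2\times L^2)$.
\end{enumerate}
\end{theo}

\begin{rema}
For $d\ge3$, Sobolev embeddings only give a $C^{1+\epsilon}$ surface and a
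$C^{\mez+\epsilon}$ velocity. For $d=2$ the condition reads
$s>(3+\sqrt{89})/8=1.554\ldots$ It should be compared with $s>2$ in~\cite{ABZ},
$s>1.8$ in~\cite{Ai}, and $s\ge1.583\ldots$ for small data in~\cite{IPT}.
\end{rema}

\begin{rema}
As in~\cite{AIT,IPT}, rough solutions are unique as limits of smooth ones. We
do not prove uniqueness among all solutions in $C^0([0,T];\cX^s)$. For $d=2$
we do not reach scaling, and we do not know whether $\delta_2$ is optimal. It
is the positive root of $8\delta^2+18\delta=1$, and it comes from the effect
of the drift of long waves on narrow beams of short waves
(see~\S\ref{S:bil}).
\end{rema}

\subsection{Results used}\label{S:used}
We rely on the following facts, for $\eta$ satisfying \eqref{depth}. Let
$\Lambda(\zeta,\xi)=\sqrt{|N|^2|\xi|^2-(\zeta\cdot\xi)^2}$.

\smallskip
\noindent\textbf{(F1)} (\cite[Sections 3 and 4.1]{ABZ}.) Let $s>s_c$ and let
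$\eta$ be bounded in $H^{s+\mez}$. Then $G(\eta):H^r\to H^{r-1}$ is bounded for
$\mez\le r\le s+\mez$. If $T_\Lambda$ is the paradifferential operator with
symbol $\Lambda$, then $G(\eta)-T_\Lambda:H^r\to H^{r-1+\epsilon}$ is bounded
for $\mez\le r\le s$ and $0<\epsilon<\min(\mez,s-s_c)$. The $H^{s-\mez}$ norm
of $G(\eta)B+\cn V$ is controlled by the $H^\mez$ norms of $\psi,V,B$. The map
$\eta\mapsto G(\eta)$ is Lipschitz on bounded sets from $W^{1,\infty}$ to
$\mathcal L(H^\mez,H^{-\mez})$.

\smallskip
\noindent\textbf{(F2)} (\cite[Sections 4--6]{ABZ}.) For $r>1+\frac d2$, a datum
in $\cX^r$ with $a\ge a_*>0$ generates a unique solution in $\cX^r$. Its
lifespan is bounded from below in terms of the norm, $h$ and $a_*$. The
solution is a Lipschitz function of the datum for the norm with one derivative
less.

\smallskip
\noindent\textbf{(F3)} (\cite{Lannes,ABZ3}.) If regular functions $\eta,f$
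depend differentiably on a parameter, so does the extension $H$ of $f$. Its
derivative is the extension of $f'-\eta'\partial_yH|_\Sigma$. In particular
$(G(\eta)\psi)'=G(\eta)(\psi'-B\eta')-\cn(V\eta')$. For a family of solutions
of \eqref{WW}, the functions $\theta=\eta'$ and $\varphi=\psi'-B\eta'$ solve
\begin{equation}\label{lin}
\partial_t\theta+\cn(V\theta)=G(\eta)\varphi,\qquad D_t\varphi+a\theta=0 .
\end{equation}

\subsection{Plan of the paper}
Near a given point and at scale $1/\lambda$, a subcritical solution is close to
a flat tilted state at rest, whatever its size. We expand around this state and
bound all the errors pointwise. The necessary product estimate is in
Section~\ref{S2}. In Section~\ref{S3} we obtain the expansions of the nonlocal
terms by testing against localized harmonic functions. This is a local version
of the identity of Ablowitz, Fokas and Musslimani~\cite{AFM}, and the bottom
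does not appear in it.

In Section~\ref{S4} we reduce the system and its linearization to a dispersive
equation with cubic errors. We use normal forms~\cite{Shatah}, and coordinates
in which the advection is quadratic, an idea found in~\cite{Wu09}. The form of
the errors is a pointwise version of the balanced estimates of~\cite{AIT}.

In Section~\ref{S5} we control these errors by interaction Morawetz
inequalities~\cite{CKSTT,PV}. This strategy was developed for quasilinear flows
in~\cite{IT,IPT0}, and for water waves in~\cite{IPT}, where transported symbols,
averaged bilinear bounds and advected Morawetz functionals already appear. The
gain for $d=2$ has two sources. We commute the equation with finite
translations, so that its source term is never differentiated. We also truncate
the Morawetz weight at a short distance, so that the drift enters only through
a second difference. Section~\ref{S6} contains the contraction estimate and the
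construction of solutions.

\section{Pointwise multilinear estimates}\label{S2}

\subsection{The unknowns}
The letters $\lambda,\mu,\nu$ denote dyadic numbers $\ge1$. The operator
$S_\lambda$ is a smooth radial frequency truncation, equal to $1$ for
$|\xi|\le\lambda$ and to $0$ for $|\xi|\ge2\lambda$. We put $\Delta_1=S_1$ and
$\Delta_\lambda=S_\lambda-S_{\lambda/2}$. Fix
$$
\delta_d<\delta<\min\Big(\frac14,s-s_c\Big),\qquad m>d .
$$
In the spirit of~\cite{Tao}, an \emph{envelope} is a positive sequence
$(c_\lambda)$ such that $\lambda^{\frac d2+\delta}c_\lambda$ is non-increasing
and $\lambda^mc_\lambda$ is non-decreasing.

In Sections~\ref{S2}--\ref{S5} we consider a \emph{regular solution}. By this
we mean a solution $(\eta,\psi)\in C^0([0,T];\cX^{d+10})$ of \eqref{WW},
together with a solution $(\theta,\varphi)\in C^0([0,T];H^{d+5})$ of
\eqref{lin}. We treat them as a single system. Set
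$$
\Theta=(\zeta,\theta),\quad\Psi=(V,\varphi),\quad
\Gamma=(\Gamma_V,G(\eta)\varphi),\quad p=(\Theta,b),\quad\dot b=D_tb .
$$
From $D_t\eta=B$, $D_tv=aN-ge_y$ and \eqref{lin} we get
\begin{equation}\label{ext}
\partial_t\Theta+\cn(V\Theta)=\Gamma,\qquad D_t\Psi=-a\Theta,\qquad D_tB=a-g .
\end{equation}
We call \emph{fields} the functions $\Psi,B$ (of order $o=-\mez$),
$\Theta,b-g$ (of order $0$) and $\Gamma,\dot b$ (of order $\mez$). Let $U_\nu$
be the vector of all the $\nu^{-o}\Delta_\nu F$, where $F$ is a field and $o$
its order. For $\nu=1$ we add one more component, $\mathfrak e^{1/2}$, where
$$
\mathfrak e=\sum_{H\in\mathscr H}\mathfrak e_H,\qquad
\mathfrak e_H(x)=\int_{\eta(x)-h/8}^{\eta(x)}\big(|H|^2+|\nabla_{x,y}H|^2\big)\,dy .
$$
Here $\mathscr H$ consists of the extension of $\varphi$ and of the derivatives
of $\phi$ of order one and two in $(t,x,y)$. Finally let
$$
\cE_\lambda=\|\Delta_\lambda\Theta\|_{L^2}+\lambda^\mez\|\Delta_\lambda(\Psi,B)\|_{L^2},
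$$
with $\|(\eta,\psi)\|_{L^2}$ added when $\lambda=1$.

Our standing assumption is that \eqref{depth} holds with $h/2$ and that, for
some envelope,
\begin{equation}\label{H}
\cE_\lambda(t)\le Lc_\lambda,\qquad 1\le c_1\le M,\qquad
\inf_\lambda\lambda^{\frac d2+\delta}c_\lambda>0 .
\end{equation}
Implicit constants may depend on $L,M,h,m,\delta$, but not on the last infimum.
We shall prove in Proposition~\ref{static} that \eqref{H} implies
\begin{equation}\label{H2}
\|U_\lambda(t)\|_{L^2}\les c_\lambda .
\end{equation}
Until then we assume \eqref{H2}.

\subsection{Majorants}
Let $k_\mu(x)=\mu^d\langle\mu x\rangle^{-d-1}$ and
$$
r_{\nu,\mu}=\big(k_{\min(\mu,\nu)}*|U_\nu|^2\big)^\mez,\qquad r_\nu=r_{\nu,\nu}.
$$
We have $|U_\nu|\les r_\nu\le(\nu/\mu)^{d/2}r_{\nu,\mu}$ for $\mu\le\nu$, and
$k_\mu*k_{\mu'}\les k_{\min(\mu,\mu')}$. Define
\begin{align*}
\eps_\lambda&=\lambda^{-\mez}\Big(1+\sum_{\mu\le\lambda}\mu^\mez\sum_{\nu\ge\mu}r_{\nu,\mu}\Big),&
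\he_\lambda&=\eps_\lambda+\sum_{\nu\ge\lambda}\Big(\frac\nu\lambda\Big)^{\frac14}r_{\nu,\lambda},\\
\rho_\lambda&=\sum_{\nu\le\lambda}\Big(\frac\nu\lambda\Big)^{m+1}r_\nu
+\sum_{\nu>\lambda}\Big(\frac\nu\lambda\Big)^{\frac d2}r_{\nu,\lambda},&
\cB_\lambda&=\sum_{\mu\le\lambda}\mu^{\frac14}\he_\mu ,
\end{align*}
and
$$
e_\lambda=\min(\eps_\lambda^2,\eps_\lambda\rho_\lambda),\qquad
\hat e_\lambda=\min(\he_\lambda^2,\eps_\lambda\rho_\lambda).
$$
These are functions of $(t,x)$. The function $\eps_\lambda$ measures the
distance to a flat state at scale $1/\lambda$, and $\rho_\lambda$ is the local
amplitude at frequency $\lambda$. From \eqref{H2} and the definitions,
\begin{equation}\label{maj}
\|\rho_\lambda\|_{L^2}\les c_\lambda,\qquad
\he_\lambda+\rho_\lambda\les\lambda^{-\delta},\qquad
1\le\mu^\mez\eps_\mu\le\lambda^\mez\eps_\lambda\quad(\mu\le\lambda).
\end{equation}
In particular $\lambda^{-1}\rho_\lambda\le\eps_\lambda^2\rho_\lambda\les e_\lambda$.
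Each majorant changes by a bounded factor when $\lambda$ is doubled. Each is
\emph{$\lambda$-temperate}, meaning that
$r(x+z)\les\langle\lambda z\rangle^Cr(x)$. If $f=O(r)$ with $r$
$\lambda$-temperate, then the image of $f$ by an operator with kernel
$O(\lambda^d\langle\lambda(x-x')\rangle^{-\infty})$ is $O(r)$. If moreover $f$
has spectrum in $|\xi|\les\lambda$, then $\nabla^jf=O(\lambda^jr)$. We use
these two remarks without comment.

\subsection{Products}
Freeze $(t,x_0,\lambda)$. Write $\bar F=S_\lambda F(x_0)$ and
$\tilde F=F-\bar F$, except that
$\tilde\eta=\eta-\bar\eta-\bar\zeta\cdot(x-x_0)$. The \emph{factors} are the
components of
$$
\lambda\tilde\eta,\qquad\lambda^\mez(\tilde\Psi,\tilde B),\qquad\tilde p,\qquad
\lambda^{-\mez}(\nabla\Psi,\nabla B,\Gamma,\dot b),\qquad\lambda^{-1}\nabla p ,
$$
and their orders are $-1,-\mez,0,\mez,1$ respectively. Fix a small $c>0$. By
Taylor's formula, a factor of order $o$ splits as
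$F^{\rm lo}+\sum_{\nu>c\lambda}F^\nu$, where $F^{\rm lo}$ has spectrum in
$|\xi|\le2c\lambda$, $F^\nu$ has spectrum in $|\xi|\sim\nu$, and
\begin{equation}\label{split}
|F^{\rm lo}(x)|\les\langle\lambda(x-x_0)\rangle^C\sum_{\nu\le\lambda}
\Big(\frac\nu\lambda\Big)^\mez r_\nu(x_0),\qquad
|F^\nu|\les\Big(\frac\nu\lambda\Big)^or_\nu .
\end{equation}
Factors of order $\le0$ are $O(\lambda^{-\delta}\langle\lambda(x-x_0)\rangle^2)$.

\begin{lemm}\label{prod}
Let $\Pi=\Phi(p)F_1\cdots F_k$, where $k\ge2$, $\Phi$ is smooth and the $F_i$
are factors. Assume that the positive orders add up to at most $1$, and that
the total order $o$ is at most $\mez$. Let $n\in C_0^\infty(\xR^d\setminus0)$.
Then, at the point $x_0$,
$$
n(D/\lambda)\Pi=
\begin{cases}
O(\hat e_\lambda)&\text{in all cases},\\
O(e_\lambda)&\text{if }o\le0,\\
O(\eps_\lambda^2\rho_\lambda)&\text{if }o\le0\text{ and }k\ge3 .
\end{cases}
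$$
Moreover $S_\lambda\Pi(x_0)=O(\min(\he_\lambda^2,\eps_\lambda))$.
\end{lemm}

\begin{proof}
Suppose first that $\Phi=1$, and split each factor. To a piece $F_i^\nu$ attach
$t_i=\nu/\lambda$ and $a_i=r_{\nu,\lambda}(x_0)$. To a low piece attach $t_i=c$
and $a_i=\eps_\lambda(x_0)$. Relabel so that $t_1\ge\dots\ge t_k$. A term
contributes only if $t_1\sim t_2$. If $n$ vanishes near $0$ and $c$ is small,
its first piece is not a low one.

Estimate the first two pieces in weighted $L^2$, and the others pointwise by
means of $r_\nu\les(\nu/\lambda)^{d/2}r_{\nu,\lambda}$. The term is then bounded
by $\prod_it_i^{o_i}a_i\prod_{i\ge3}t_i^{d/2}$. The partial sums of the $o_i$
are at most $1$, so $\prod t_i^{o_i}\les(t_2/t_k)t_k^o$. Since $d\ge2$, the term
is bounded by a multiple of
$$
t_k^o\,a_{k-1}a_k\prod_{i\le k-2}t_i^{d/2}a_i .
$$
Now $\sum a_i\les\eps_\lambda$, $\sum t_i^{1/4}a_i\les\he_\lambda$ and
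$\sum t_i^{d/2}a_i\les1$. The last sum is $O(\rho_\lambda)$ if the low piece is
omitted. All the claims follow, because $t_k^o$ is bounded by a multiple of
$(t_{k-1}t_k)^{1/4}$, of $t_{k-1}^{d/2}$, and of $1$ when $o\le0$.

In general, expand $\Phi$ around $\bar p$ to order $K$. The polynomial part has
been treated. At most two factors have positive order. By \eqref{split}, the
weighted $L^2$ average of any factor at scale $1/\lambda$ is
$O(\min(1,\lambda^{m+1}\rho_\lambda))$. So the remainder contributes
$O(\lambda^{m+1-K\delta}\rho_\lambda)$, which is $O(\lambda^{-1}\rho_\lambda)$
for $K$ large.
\end{proof}

\section{The Dirichlet--Neumann operator and the Taylor coefficient}\label{S3}

\subsection{A local Green identity}
With $(t,x_0,\lambda)$ frozen and $\Lambda=\Lambda(\bar\zeta,\xi)$, introduce the
Fourier multipliers
$$
A=\frac{\Lambda-i\bar\zeta\cdot\xi}{1+|\bar\zeta|^2},\qquad J=\bar\zeta+\frac{i\xi}{A}.
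$$
They satisfy $J\cdot i\xi=-\Lambda$.

\begin{lemm}\label{green}
Let $H$ be a linear combination, with bounded coefficients, of elements of
$\mathscr H$, and let $f=H|_\Sigma$. Let $n\in C_0^\infty(\xR^d\setminus0)$. If
$K$ is large enough, then at $x_0$
$$
\sum_{k=0}^K\frac1{k!}\,n(D/\lambda)A^k
\Big(\tilde\eta^k\partial_NH+J\cdot(\tilde\eta^k\nabla f)\Big)
=O(\lambda^{-1}\rho_\lambda).
$$
\end{lemm}

\begin{proof}
Take $x_0=0$. Call a term negligible if it is
$O(\lambda^{-m-2}(k_1*\mathfrak e_H)^\mez(0))$. Such a term is
$O(\lambda^{-1}\rho_\lambda)$. For a Lipschitz function $u$ on $\xR^d$,
\begin{equation}\label{weak}
\Big|\int u\,\partial_NH\,dx\Big|+\Big|\int u\nabla f\,dx\Big|
\les\int(|u|+|\nabla u|)\,\mathfrak e_H^{1/2}\,dx .
\end{equation}
Indeed $|f|\les\mathfrak e_H^{1/2}$, and the first integral equals
$\iint\nabla_{x,y}(u\,\chi_0(y-\eta))\cdot\nabla_{x,y}H$ for a cut-off $\chi_0$.
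This settles the case of bounded $\lambda$.

Let $y'=y-\bar\eta-\bar\zeta\cdot x$. The function $e^{-ix\cdot\xi+Ay'}$ is
harmonic, and its derivative $\partial_N$ equals
$\cn(Je^{-ix\cdot\xi+A\tilde\eta})$. So
$$
\Upsilon(x,y)=(2\pi)^{-d}\int n(\xi/\lambda)e^{-ix\cdot\xi+Ay'}\,d\xi
$$
is harmonic and $\partial_N\Upsilon=\cn(\Upsilon_J|_\Sigma)$, where $\Upsilon_J$
is defined with $nJ$ in place of $n$. Since $\RE A\gtrsim|\xi|$, these functions
and their derivatives decay rapidly in $\lambda|(x,y')|$ in the region
$y'\le1/\lambda$.

Let $\chi$ be a cut-off to the ball $|(x,y')|\le\lambda^{-1+\delta/4}$. There
$\lambda|\tilde\eta|\les\lambda^{-\delta/2}$. Green's formula gives
$$
\int\chi\,(\Upsilon\partial_NH-f\partial_N\Upsilon)\,dx
=\iint_\Omega\nabla_{x,y}\chi\cdot(\Upsilon\nabla_{x,y}H-H\nabla_{x,y}\Upsilon).
$$
Terms containing $\nabla\chi$ are negligible. After an integration by parts we
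find that $\int\chi(\Upsilon\partial_NH+\Upsilon_J\cdot\nabla f)\,dx$ is
negligible. Finally replace the traces of $\chi\Upsilon$ and $\chi\Upsilon_J$ by
the Taylor polynomials of degree $K$ of $\Upsilon$ and $\Upsilon_J$ in the
variable $y'=\tilde\eta$. The differences and their gradients are
$O(\lambda^{d+1-K\delta}\langle x\rangle^{-d-1})$, and \eqref{weak} applies.
\end{proof}

\subsection{Expansions}
\begin{prop}\label{expa}
Let $n=n(D/\lambda)$ with $n\in C_0^\infty(\xR^d\setminus0)$. At the point $x_0$,
\begin{align}
n\Gamma&=n\Lambda\Psi-nA\big(\tilde\eta\Gamma+J\cdot(\tilde\eta\nabla\Psi)\big)
+O(\lambda^\mez\eps_\lambda^2\rho_\lambda),\label{eG}\\
nb&=n\,\ell_0(\bar p,D)\zeta+O(e_\lambda),\label{eb}\\
n\dot b&=n\,\ell_1(\bar p,D)v+O(\lambda^\mez\hat e_\lambda),\label{edb}
\end{align}
where $\ell_j(p,\xi)$ is smooth and homogeneous of degree $j$ in $\xi\ne0$.
Formula \eqref{eG} also holds with $(B,\Gamma_B)$ in place of $(\Psi,\Gamma)$.
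\end{prop}

\begin{proof}
In each case we apply Lemma~\ref{green} and estimate the products by
Lemma~\ref{prod}. For \eqref{eG}, $H$ is a component of $\nabla_{x,y}\phi$ or the
extension of $\varphi$.

Let $\mathcal T=\partial_t+\bar v\cdot\nabla_{x,y}$, with $\bar v$ constant. For
\eqref{eb} take $H=\mathcal T\phi$. By \eqref{defa},
$$
H|_\Sigma=\mez|\bar v|^2-\mez|\tilde v|^2-g\eta,\qquad
\partial_NH=b-g-\tilde v\cdot\Gamma_v .
$$
The terms which are linear in the factors are $nb$ and multipliers applied to
$\zeta$. All the other terms have total order $\le0$.

For \eqref{edb} we use $\mathcal TH$, with the same $H$. The chain rule and the
harmonicity of $H$ give, on $\Sigma$,
\begin{equation}\label{TH}
\begin{aligned}
\mathcal TH&=D_t(H|_\Sigma)-\tilde v\cdot\nabla_{x,y}H,\\
\partial_N\mathcal TH&=(D_t+\cn V)\partial_NH
+\cn\big((\tilde v\cdot N)\nabla_xH-\tilde V\partial_NH\big).
\end{aligned}
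\end{equation}
The trace of $\nabla_{x,y}H$ is linear in $\nabla(H|_\Sigma)$ and $\partial_NH$,
with coefficients smooth in $\zeta$. Using \eqref{Gv} and \eqref{ext}, we find
$$
\mathcal TH|_\Sigma=\text{const}+\Pi_1,\qquad
\partial_N\mathcal TH=\dot b+\Pi_0+\cn\Pi_2 .
$$
Here $\Pi_1,\Pi_2$ are combinations of monomials $\tilde v$ and
$\tilde v\tilde v\nabla v$, and $\Pi_0$ is a combination of monomials
$\nabla v$, $\tilde v\nabla p$ and $\tilde v\nabla v\nabla v$. The coefficients
are smooth functions of $p$. Write
$\tilde\eta^k\nabla\Pi_j=\nabla(\tilde\eta^k\Pi_j)-k\tilde\eta^{k-1}\tilde\zeta\Pi_j$
for $j=1,2$, and $\Phi(p)=\Phi(\bar p)+\tilde p\,\Phi_1(p)$ in the terms with a
single factor. Then every nonlinear term is $\lambda^\mez$ times an expression
covered by Lemma~\ref{prod}.
\end{proof}

\subsection{Fixed time bounds}
\begin{prop}\label{static}
Assumption \eqref{H} implies \eqref{H2}.
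\end{prop}

\begin{proof}
The pair $(\eta,\psi)$ is bounded in $\cX^{s'}$ with $s'=s_c+\delta/2>3/2$,
since $\nabla\psi=V+B\zeta$. By (F1), \eqref{Gv}, \eqref{defa} and \eqref{TH}
with $\bar v=0$, the traces of $\phi$ and of all $H\in\mathscr H$ are bounded in
$H^\mez$. The functions $\partial_t^j\phi$ are the extensions of their traces,
by (F3). So they are bounded in $H^1$ of the strip of width $h/2$ under
$\Sigma$, as is the extension of $\varphi$. A harmonic function which is bounded
in $L^2$ of such a strip, with trace bounded in $H^\mez$, is bounded in $H^1$ of
a thinner strip. To see this, subtract a lifting of the trace and use
Caccioppoli's inequality. Applying this twice gives $\|\mathfrak e\|_{L^1}\les1$.

Up to explicit products, $\Gamma$, $b-g$ and $\dot b$ are of the form
$\partial_NH$. Hence their dyadic pieces are $O(\lambda^C)$ in $L^2$.

Let $F$ be successively $\Gamma$, $b-g$ and $\dot b$. Put
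$L'=1+\sup_\lambda c_\lambda^{-1}\lambda^{-o}\|\Delta_\lambda F\|_{L^2}$, which
is finite by regularity. The identity used for $F$ in Proposition~\ref{expa} is
affine in $F$, and otherwise involves only fields which have already been
bounded. Repeat its proof with the majorants built from these fields and from
$F/L'$. By \eqref{maj} we obtain
$$
\lambda^{-o}\|\Delta_\lambda F\|_{L^2}\les(1+\lambda^{-\delta}L')c_\lambda ,
$$
with an additional term $\|b\|_{L^\infty}c_\lambda$ when $F=b-g$. In that case
$\|b\|_{L^\infty}\les\lambda_0^C+\lambda_0^{-\delta}L'$ for any $\lambda_0$.
Using the polynomial bound for $\lambda\le\lambda_0$, we get in all cases
$L'\les\lambda_0^{C+m}+\lambda_0^{-\delta}L'$. Take $\lambda_0$ large.
\end{proof}

The part of this proof which concerns $b$ uses neither the evolution nor the
sign of $a$. Thus $a$ is bounded in $C^\delta$ on any set of smooth pairs which
is bounded in $\cX^s$ and on which \eqref{depth} holds uniformly.

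\section{Reduction of the system}\label{S4}

We now assume also that $p$ takes its values at a fixed positive distance from
the complement of a compact convex set $\mathcal K\subset\{b>0\}$. Constants
denoted $C_0$ depend on $\mathcal K$ and $m$, but not on $L$. We fix a dyadic
$\nu_0$, large in terms of $L$, and implicit constants may depend on it. Put
$$
p_\lambda=S_\lambda p,\quad V_\lambda=S_\lambda V,\quad
D_\lambda=\partial_t+V_\lambda\cdot\nabla,\quad
\fg_\lambda=S_\lambda(\nabla\Psi,\nabla B,\Gamma,\dot b),\quad
\omega(p,\xi)=\sqrt{a\Lambda(\zeta,\xi)} .
$$
Then $p_\lambda\in\mathcal K$ for $\lambda\ge\nu_0$, and
$\fg_\lambda=O(\lambda^\mez\eps_\lambda)$. For $\nu\le\nu_0$ we have
$\eps_\nu\sim1$, so these frequencies can be put in the quadratic errors.

\subsection{Waves}
A symbol $n(t,x,\xi)$, with $\xi$ in a fixed compact set, is \emph{slow at scale
$\lambda$} if it satisfies, together with its $\xi$-derivatives,
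$$
n=O(1),\qquad\nabla_xn=O(\lambda\eps_\lambda),\qquad
D_\lambda n=O(\lambda^\mez\eps_\lambda).
$$
By \eqref{maj} it is then slow at all larger scales. The function $p_\lambda$ is
slow. Indeed $D_\lambda p_\lambda(x_0)=S_\lambda(D_tp-\tilde V\cdot\nabla p)(x_0)$
and $D_tp=(\Gamma-\Theta\cn V,\dot b)$, so Lemma~\ref{prod} gives
\begin{equation}\label{Dp}
D_\lambda p_\lambda=\Phi(p_\lambda)\fg_\lambda
+O\big(\lambda^\mez\min(\eps_\lambda,\he_\lambda^2)\big),\qquad\Phi\text{ smooth}.
\end{equation}
For compactly supported slow symbols, write $n_j$ for $n_j(t,x,D/\lambda)$.
Inspection of the kernels shows that, if $f=O(r)$ with $r$ $\lambda$-temperate,
\begin{equation}\label{calc}
n_1(n_2f)=(n_1n_2)f+O(\eps_\lambda r),\qquad
[D_\lambda,n_1]f=O(\lambda^\mez\eps_\lambda r).
\end{equation}

\begin{defi}
Let $\nu>\nu_0$ and let $r,\mathfrak f$ be $\nu$-temperate. A \emph{wave} of
frequency $\nu$, sign $\iota=\pm$, size $r$ and defect $\mathfrak f$ is a
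function $f$ with spectrum in $|\xi|\sim\nu$ such that
$$
f=O(r),\qquad\big(D_\nu+i\iota\,\omega(p_\nu,D)\big)f=O(\mathfrak f).
$$
It is \emph{standard} if $r=r_\nu$ and $\mathfrak f=\nu^\mez e_\nu$.
\end{defi}

Apply a slow symbol to a wave, and project on a slightly larger annulus. By
\eqref{calc}, the projection changes the result by $O(\eps_\nu r)$, and we obtain
a wave of defect $\mathfrak f+\nu^\mez\eps_\nu r$. Standard waves remain
standard.

For a slow symbol $n$ supported away from $\xi=0$, define
$$
W^\pm[n](x_0)=n(t,x_0,D/\lambda)\big(\sqrt{\bar a}\,\Theta\pm i\sqrt\Lambda\,\Psi^\flat\big)(x_0),
\qquad\Psi^\flat=\Psi+\bar\Theta B,\quad\bar a=a(\bar p).
$$
The coefficients are frozen at the point of evaluation $x_0$.

\begin{lemm}\label{waves}
Let $\lambda>\nu_0$ and let $F$ be a field of order $o$. There are smooth
homogeneous symbols $\ell^\pm(p,\xi)$ such that
\begin{equation}\label{FW}
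\lambda^{-o}n(t,x,D/\lambda)F=W^+[n\ell^+]+W^-[n\ell^-]+O(e_\lambda).
\end{equation}
Moreover $\lambda^{-o}\Delta_\lambda F$ is a sum of standard waves with spectrum
in $\lambda/3\le|\xi|\le3\lambda$, up to $O(e_\lambda)$. For $F=\dot b$, replace
$e_\lambda$ by $\hat e_\lambda$ in both error terms.
\end{lemm}

\begin{proof}
The functions $W^\pm$ determine $\Theta$ and $\Psi^\flat$. By \eqref{eG} for
$B$,
$$
n\cn(V+\bar\zeta B)=n(\bar\zeta\cdot\nabla-\Lambda)B+O(\lambda^\mez e_\lambda).
$$
The symbol $i\bar\zeta\cdot\xi-\Lambda$ is elliptic, so this determines $B$, and
then $\Psi$. Proposition~\ref{expa} gives the other fields. This proves
\eqref{FW}.

Let $\Gamma^\flat=\Gamma+\bar\Theta\Gamma_B$. With constant barred quantities,
\eqref{ext} reads
$$
(\partial_t+\bar V\cdot\nabla)\Theta=\Gamma^\flat-\cn(\tilde V\tilde\Theta),\qquad
(\partial_t+\bar V\cdot\nabla)\Psi^\flat=-a\tilde\Theta-\tilde V\cdot\nabla\Psi^\flat-g\bar\Theta .
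$$
Inserting \eqref{eG} and expanding $a(p)$, we get
\begin{equation}\label{DW}
\begin{aligned}
D_\lambda W^+[n]={}&-i\lambda^\mez W^+[\omega n]+W^+[D_\lambda n]
+D_\lambda p_\lambda\cdot\partial_{\bar p}W^+[n]\\
&-n(t,x_0,D/\lambda)\mathcal Q+O(\lambda^\mez\eps_\lambda^2\rho_\lambda),
\end{aligned}
\end{equation}
where $\partial_{\bar p}$ acts on $\bar a,\Lambda,\bar\Theta$ in the definition of
$W^+$, and
$$
\mathcal Q=\sqrt{\bar a}\Big(\cn(\tilde V\tilde\Theta)
+A\big(\tilde\eta\Gamma^\flat+J\cdot(\tilde\eta\nabla\Psi^\flat)\big)\Big)
+i\sqrt\Lambda\Big((a'(\bar p)\tilde p)\tilde\Theta+\tilde V\cdot\nabla\Psi^\flat\Big).
$$
By Lemma~\ref{prod}, all the terms on the right of \eqref{DW} but the first are
$O(\lambda^\mez e_\lambda)$. The equation for $W^-$ is the conjugate one. The
second claim follows.
\end{proof}

Applying the symbol $i\iota/\omega$ to a wave integrates it in time. So for
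$\nu>\nu_0$ there are real functions $\mathfrak v_\nu,\mathfrak h_\nu$ such that
$\nu\mathfrak v_\nu$ and $\mathfrak h_\nu$ are sums of standard waves with
spectrum in $\nu/4\le|\xi|\le4\nu$, and
\begin{equation}\label{prim}
D_\nu\mathfrak v_\nu=\Delta_\nu V+O(\nu^{-\mez}\eps_\nu^2),\qquad
D_\nu\mathfrak h_\nu=\fg_\nu-\fg_{\nu/2}+O(\nu^\mez\he_\nu^2).
\end{equation}
The constants in Lemma~\ref{waves} and in \eqref{prim} do not depend on $\nu_0$.

\subsection{Normal forms}
Let $f_1,f_2$ be waves of frequencies $\nu_1\le\nu_2$ and signs
$\iota_1,\iota_2$. A \emph{bilinear form at scale $\lambda$} is an expression
$$
Q(f_1,f_2)=\iint e^{ix\cdot(\xi_1+\xi_2)}
q\Big(t,x,\frac{\xi_1}{\nu_1},\frac{\xi_1+\xi_2}\lambda\Big)
\hat f_1(\xi_1)\hat f_2(\xi_2)\,d\xi_1d\xi_2 ,
$$
where $q$ is slow at scale $\lambda$ and supported where $|\xi_1|\sim\nu_1$ and
$2\lambda\le|\xi_1+\xi_2|\le300\lambda$. It is the integral of
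$f_1(x_1)f_2(x_2)$ against a kernel of mass $O(1)$ which decays rapidly in
$\lambda|x-x_2|$ and in $\nu_1|x_2-x_1|$. Let
$P^\circ=D_\lambda+i\lambda^\mez\omega^\circ(t,x,D/\lambda)$, where
$\omega^\circ$ is any compactly supported slow symbol equal to
$\omega(p_\lambda,\xi)$ for $2\le|\xi|\le300$.

\begin{lemm}\label{NF}
Put $\nu_*=\min(\nu_1,\lambda)$ if $\iota_2=+$, and $\nu_*=\lambda$ if
$\iota_2=-$. To each $Q$ one can associate $\cN$, equal to $\nu_*^{-1/2}$ times a
bilinear form at scale $\lambda$, with the following properties.

$(i)$ Let $\nu_1\les\lambda\sim\nu_2$. Let $r',r''$ be the sizes of $f_1,f_2$, and
let $\mathfrak f'$ be the defect of $f_1$. Then
$$
P^\circ\cN(f_1,f_2)=Q(f_1,f_2)+\cN\big(f_1,(D_\lambda+i\iota_2\omega(p_\lambda,D))f_2\big)
+O\big(\nu_*^{-\mez}(\mathfrak f'+\lambda^\mez\eps_\lambda r')r''\big).
$$

$(ii)$ For standard waves, and sums over $\nu_1\sim\nu_2\gtrsim\lambda$,
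$$
\sum\lambda^\mez|\cN(f_1,f_2)|\les\eps_\lambda\rho_\lambda,\qquad
\sum\lambda^\mez|P^\circ\cN(f_1,f_2)-Q(f_1,f_2)|\les\cB_\lambda^2\rho_\lambda .
$$
\end{lemm}

\begin{proof}
The function $\omega^2$ is a Euclidean norm in $\xi$. If $l_1\ge l_2\ge l_3$ are
the sides of a triangle, then
$\sqrt{l_2}+\sqrt{l_3}-\sqrt{l_1}\ge(2-\sqrt2)\sqrt{l_3}$. Hence
$$
\Phi=\omega(p_\lambda,\xi_1+\xi_2)-\iota_1\omega(p_\lambda,\xi_1)-\iota_2\omega(p_\lambda,\xi_2)
$$
satisfies $|\Phi|\gtrsim\nu_*^{1/2}$ on the relevant frequencies. Its derivatives
with respect to $p_\lambda$, $\xi_1/\nu_1$ and $(\xi_1+\xi_2)/\lambda$ are
$O(|\Phi|)$. Let $\cN$ have symbol $q/(i\Phi)$, cut off to $|\xi_2|\sim\nu_2$.

Let $P_j=\partial_t+V_\lambda(x)\cdot\nabla+i\iota_j\omega(p_\lambda(x),D)$, with
coefficients frozen at the output point $x$. Since the symbol is slow,
$$
P^\circ\cN(f_1,f_2)=Q(f_1,f_2)+\cN(P_1f_1,f_2)+\cN(f_1,P_2f_2),
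$$
up to $\lambda^\mez\eps_\lambda$ times the kernel bound for $\cN(f_1,f_2)$. If
$f_j$ has frequency $\nu$, size $r$ and defect $\mathfrak f$, then
\begin{equation}\label{frz}
|P_jf_j(x')|\les\mathfrak f(x')+\Big(\nu|V_\nu(x')-V_\lambda(x)|
+\nu^\mez|p_\nu(x')-p_\lambda(x)|\Big)r(x').
\end{equation}
Below we omit polynomial weights, which the kernel absorbs. For $\nu\les\lambda$
the bracket in \eqref{frz} is $O(\lambda^\mez\eps_\lambda(x))$, by \eqref{maj}.
This proves $(i)$.

For $(ii)$ let $\nu\sim\nu_1\sim\nu_2$, and let $r_\nu$ stand for
$r_{\nu_1}+r_{\nu_2}$. Then $\lambda^\mez|\cN|\les r_{\nu,\lambda}^2$, which gives
the first bound. The definition of $\eps_\nu$ gives
$k_\lambda*\eps_\nu^2\les(\lambda/\nu)^\mez\he_\lambda^2$. So the defects
contribute $O(\lambda^\mez\he_\lambda^2(\nu/\lambda)^{d/2}r_{\nu,\lambda})$ to the
second sum. The bracket in \eqref{frz} is bounded by a multiple of
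$$
\nu\Big(\lambda^{-\mez}\eps_\lambda+\sum_{\lambda<\mu\le\nu}\mu^{-\mez}
\Big(\frac\mu\lambda\Big)^{\frac d2}r_{\mu,\lambda}\Big)(x)
\les\lambda^\mez\Big(\frac\nu\lambda\Big)^{\frac d2+\frac14}\he_\lambda(x),
$$
and it contributes this quantity times $r_{\nu,\lambda}^2$. Both sums over $\nu$
are $O(\lambda^\mez\he_\lambda^2\rho_\lambda)$.
\end{proof}

\subsection{Change of variables}
\begin{lemm}\label{coord}
There are diffeomorphisms $Y_\lambda(t,\cdot)$ of $\xR^d$, equal to the identity
for $\lambda\le\nu_0$, such that $|\nabla Y_\lambda-I|\le\frac1{10}$ and
$\nabla Y_\lambda$ is slow at scale $\lambda$. The function
$\nu(Y_\nu-Y_{\nu/2})$ is a sum of standard waves with spectrum in
$\nu/8\le|\xi|\le5\nu$. The drift $Z_\lambda=D_\lambda Y_\lambda$ satisfies
\begin{equation}\label{Z}
\nabla^j(Z_\nu-Z_{\nu/2})=O(\nu^{j-\mez}\eps_\nu^2),\qquad j\ge0 .
\end{equation}
In particular $Z_\lambda=O(1)$ and
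$\nabla Z_\lambda=O(\min(\cB_\lambda^2,\lambda^\mez\eps_\lambda))$.
\end{lemm}

\begin{proof}
For $\nu>\nu_0$ set $Y_\nu=Y_{\nu/2}-\mathfrak v_\nu\cdot\nabla Y_{\nu/64}$. By
induction, the spectra are as stated, $\nabla Y_\lambda-I=O(\nu_0^{-\delta})$, and
$\nabla^2Y_\lambda=O(\lambda\eps_\lambda)$. Next,
\begin{equation}\label{DY}
D_\lambda\partial_iY_\lambda=\partial_iZ_\lambda-\partial_iV_\lambda\cdot\nabla Y_\lambda,
\end{equation}
and
$$
Z_\nu-Z_{\nu/2}=(\Delta_\nu V-D_\nu\mathfrak v_\nu)\cdot\nabla Y_{\nu/64}
+\Delta_\nu V\cdot\nabla(Y_{\nu/2}-Y_{\nu/64})-\mathfrak v_\nu\cdot D_\nu\nabla Y_{\nu/64}.
$$
Suppose that $|\nabla Z_\nu|\le C_1\nu^\mez\eps_\nu$ for $\nu<\lambda$. Then
\eqref{Z} holds for $\nu_0<\nu\le\lambda$ with constant $C(1+C_1)$, since the
spectrum lies in $|\xi|\les\nu$. By \eqref{maj},
$|\nabla Z_\lambda|\le C(1+(1+C_1)\nu_0^{-\delta})\lambda^\mez\eps_\lambda$, with
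$C$ independent of $\nu_0$. The induction closes if $\nu_0$ is large.
\end{proof}

Let $\mathbf p_\nu=(p_\nu,\nabla Y_\nu)$. In the variable $X=Y_\nu(t,x)$ the dual
variable $\Xi$ is given by $\xi_i=\partial_iY_\nu\cdot\Xi$. Put
$$
\uZ_\nu=Z_\nu\circ Y_\nu^{-1},\qquad\up_\nu=\mathbf p_\nu\circ Y_\nu^{-1},\qquad
\uo(\mathbf p,\Xi)=\omega(p,\xi).
$$
Then $D_\nu=\partial_t+\uZ_\nu\cdot\nabla_X$. All the majorants are transported by
the single map $\lim Y_\nu$. For a $\nu$-temperate function this is equivalent to
using $Y_\nu$. Slow symbols and waves in the variable $X$ are defined as before,
with $(\uZ_\nu,\up_\nu,\uo)$ in place of $(V_\nu,p_\nu,\omega)$.

\begin{lemm}\label{transfer}
In the variable $X$, \eqref{calc} and Lemma~\ref{NF}$(i)$ remain true, and
$\uZ_\nu$ satisfies \eqref{Z}. If $\Phi$ is smooth and $\nu>\nu_0$, then
$\Phi(\up_\nu)-\Phi(\up_{\nu/2})$ is a sum of standard waves with spectrum in
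$|\Xi|\le7\nu$, and of a remainder which is $O(\eps_\nu^2)$ with gradient
$O(\nu\eps_\nu^2)$.
\end{lemm}

\begin{proof}
We have $\nabla^j(Y_\nu^{-1}-Y_{\nu/2}^{-1})=O(\nu^{j-1}\eps_\nu)$. So replacing
$Y_{\nu/2}$ by $Y_\nu$ changes $\uZ_{\nu/2}$ by $O(\nu^{-\mez}\eps_\nu^2)$ and
$\up_{\nu/2}$ by $O(\eps_\nu^2)$, and each derivative costs a factor $\nu$. This
gives \eqref{Z}. It also gives the bounds on the gradients and increments of
$\uZ_\nu,\up_\nu$ which were used in \eqref{calc} and Lemma~\ref{NF}$(i)$.

Changing variables in the kernel and freezing $\nabla Y_\nu$ gives, for a slow
symbol $n$ and $f=O(r)$,
\begin{equation}\label{chg}
\big(n(X,D_X/\nu)(f\circ Y_\nu^{-1})\big)\circ Y_\nu=n'(x,D_x/\nu)f+O(\eps_\nu r),
\qquad n'(x,\xi)=n(X,\Xi).
\end{equation}
Apply this to a standard wave $f$, to its gradient and to its equation. It shows
that $f\circ Y_\nu^{-1}$ is a standard wave in $X$, up to a remainder as in the
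statement. We conclude by Lemmas~\ref{waves} and~\ref{coord} and Taylor's
formula.
\end{proof}

\subsection{The reduced equation}
Let $\uo^\circ$ be $\uo$ times a radial cut-off in $C_0^\infty(\xR^d\setminus0)$
equal to $1$ for $1\le|\Xi|\le400$. Let $\cL_\lambda$ be the symmetric part of
$\lambda^\mez\uo^\circ(\up_\lambda,D_X/\lambda)$. Its kernel is real. Set
$$
P_\lambda=\partial_t+\uZ_\lambda\cdot\nabla_X+i\cL_\lambda .
$$
Take finitely many functions $\chi\in C_0^\infty(\{20<|\Xi|<200\})$ whose sum is
$1$ for $25\le|\Xi|\le160$, each supported in a ball of small radius $\gamma$.
For each $\chi$, let $\chi^0$ be equal to $1$ on this ball and supported in its
double.

\begin{prop}\label{red}
For each $\chi$ and $\lambda>\nu_0$ there is a vector valued function
$w=w_{\lambda,\chi}(t,X)$ such that, with $w^0=\chi^0(D_X/\lambda)w$,
\begin{gather}
P_\lambda w=O(\cB_\lambda^2\rho_\lambda),\qquad
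|w|+\lambda^{-1}|\nabla w|\les\min(\eps_\lambda,\rho_\lambda),\qquad
w-w^0=O(\eps_\lambda\rho_\lambda),\label{Pw}\\
\|w\|_{L^2}\le C_0\sum_{\lambda\le\nu\le2^9\lambda}\cE_\nu+O(\lambda^{-\delta}c_\lambda),\label{up}\\
|U_{64\lambda}|\circ Y_\lambda^{-1}\le C_0\sum_\chi\big(k_\lambda*|w^0_{\lambda,\chi}|^2\big)^\mez
+O(\eps_\lambda\rho_\lambda).\label{rec}
\end{gather}
In this statement $C_0$ may also depend on $\gamma$.
\end{prop}

\begin{proof}
Call \emph{removable} a sum of the following terms, with $O(1)$ terms for each
choice of frequencies:
\begin{enumerate}
\item[(a)] errors $O(\cB_\lambda^2\rho_\lambda)$;
\item[(b)] $\nu\lambda^{-\mez}Q(f_1,f_2)$, where $f_1$ is a standard wave of
frequency $\nu\le\lambda$, and $f_2$ is a wave of frequency $\sim\lambda$, size
$\rho_\lambda$ and defect $\lambda^\mez\eps_\lambda\rho_\lambda$;
\item[(c)] $\nu^\mez Q(f_1,f_2)$, with $f_1,f_2$ as in (b) and $\iota_2=-$;
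\item[(d)] $\lambda^\mez Q(f_1,f_2)$, with standard waves of frequencies
$\nu_1\sim\nu_2\gtrsim\lambda$.
\end{enumerate}
In (b) and (c) the corrector of Lemma~\ref{NF} is
$O((\nu/\lambda)^\mez r_\nu\rho_\lambda)$. Hence a removable expression equals
$P^\circ\cN+O(\cB_\lambda^2\rho_\lambda)$, for some function $\cN$ with
$|\cN|+\lambda^{-1}|\nabla\cN|\les\eps_\lambda\rho_\lambda$.

\smallskip
\noindent\textsc{Step 1.} Let $\fm$ be a matrix valued slow symbol supported in
$18\le|\xi|\le220$. We claim that
\begin{equation}\label{st1}
D_\lambda W^+[\fm]+i\lambda^\mez W^+[\omega\fm]
=W^+[\mathcal D\fm+\fm\beta_\lambda]+\text{removable},
\end{equation}
where $\mathcal D=D_\lambda-\sum_i(\partial_iV_\lambda\cdot\xi)\partial_{\xi_i}$
and $\beta_\lambda=\fg_\lambda\cdot n^+(p_\lambda,\xi)$. Here $n^+$ is smooth and
does not depend on $\lambda$ or $\fm$.

Start from \eqref{DW}. Split each of the two factors in the terms of $\mathcal Q$
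into its dyadic pieces $\nu>\lambda$ and its low part. Two low parts do not
contribute. Two high parts give terms (d). Consider a low part times a high
part.

If the low factor is $\tilde p$ or $\tilde\eta$, it is a sum over $\nu\le\lambda$
of Taylor remainders of dyadic pieces. Each of them carries a factor
$\nu/\lambda$, and we get terms (b).

If the low factor is $\Gamma^\flat$ or $\nabla\Psi^\flat$, subtract its value at
$x_0$. If it is $\tilde V$, subtract $(x-x_0)\cdot\nabla V_\lambda(x_0)$. The
remainders carry a factor $(\nu/\lambda)^{3/2}$ and give terms (b).

In all these terms we have replaced dyadic pieces by waves. By
Lemma~\ref{waves} and the bound on $k_\lambda*\eps_\nu^2$ used in
Lemma~\ref{NF}, this costs errors (a). The frequencies $\nu\le\nu_0$ also give
errors (a).

The subtracted terms are linear in $\fg_\lambda(x_0)$. By \eqref{Dp}, so is the
term containing $D_\lambda p_\lambda$, up to an error (a). The factor $x-x_0$
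acts as a $\xi$-derivative. When this derivative falls on $\fm$, it produces the
second part of $\mathcal D\fm$. By \eqref{FW}, the rest has the form
$W^+[\fm\,\fg_\lambda\cdot n^+]+W^-[\fm\,\fg_\lambda\cdot n^-]$, up to errors (a).
The symbols $n^\pm$ do not depend on $\lambda$, by homogeneity. Decomposing
$\fg_\lambda$ into waves turns the $W^-$ term into terms (c) and (a). This proves
\eqref{st1}.

\smallskip
\noindent\textsc{Step 2.} We choose $\fm$. Write
$\beta_\nu=\fg_\nu\cdot n(\mathbf p_\nu,\Xi)$, and regard $\Xi$ as a parameter in
a fixed annulus. Set
$$
E_{\nu_0}=I,\qquad E_\nu=E_{\nu/2}(I-\mathfrak s_\nu),\qquad
\mathfrak s_\nu=\mathfrak h_\nu\cdot n(\mathbf p_\nu,\Xi).
$$
Then $E_\nu-I=O(\nu_0^{-\delta})$ in each $C^k_\Xi$. For $\nu\le\lambda$ we have
$|D_\lambda\mathfrak s_\nu|+\lambda^{-\mez}|\nabla\mathfrak s_\nu|
\les\nu^\mez(r_\nu+\eps_\nu^2)$. These bounds sum to $O(\lambda^\mez\eps_\lambda)$,
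so $E_\lambda$ is slow. Let $R_\nu=D_\nu E_\nu+E_\nu\beta_\nu$. Then
$$
R_\nu=R_{\nu/2}(I-\mathfrak s_\nu)+E_{\nu/2}(\beta_\nu-\beta_{\nu/2}-D_\nu\mathfrak s_\nu)
+O(\nu^\mez\eps_\nu^2).
$$
The middle term is $O(\nu^\mez\he_\nu^2)$ by \eqref{prim}. Therefore
$R_\lambda=O(\cB_\lambda^2)$.

Now let $\Xi=\Xi(t,x,\xi)$ be defined by $Y_\lambda$, and put
$\fm=\chi(\Xi)E_\lambda(t,x,\Xi)$. By \eqref{DY},
$\mathcal D\Xi=O(|\nabla Z_\lambda|)=O(\cB_\lambda^2)$. So
$\mathcal D\fm+\fm\beta_\lambda=O(\cB_\lambda^2)$, together with its
$\xi$-derivatives. The whole right side of \eqref{st1} is thus removable.

\smallskip
\noindent\textsc{Step 3.} We compare $\lambda^\mez W^+[\omega\fm]$ with
$\cL_\lambda W^+[\fm]$, where $\cL_\lambda$ is pulled back to the variable $x$.
The function $\mathbf c=(\mathbf p_\lambda,E_\lambda)$ satisfies
\begin{equation}\label{ctrl}
\nabla\mathbf c=\sum_{\nu_0<\nu\le\lambda}\nu\,\mathbf c_\nu f_\nu+O(\lambda^\mez\cB_\lambda^2),
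\end{equation}
where the $f_\nu$ are vectors of standard waves with spectrum in $|\xi|\le5\nu$,
and the $\mathbf c_\nu$ are slow at scale $\lambda$. For $\mathbf p_\lambda$ this
follows from Lemmas~\ref{waves} and~\ref{coord}. For $E_\lambda$ use
$\nabla E_\lambda=-\sum_\nu E_{\nu/2}(\nabla\mathfrak s_\nu)E_\nu^{-1}E_\lambda$.

Let $K(\mathbf p,\cdot)$ be the inverse Fourier transform of
$\uo^\circ(\mathbf p,\cdot)$. The pulled back kernel of $\cL_\lambda$ is
$$
\mez\lambda^{d+\mez}\big(K(\mathbf p_\lambda(x),\cdot)+K(\mathbf p_\lambda(x'),\cdot)\big)
\big(\lambda(Y_\lambda(x)-Y_\lambda(x'))\big)\det\nabla Y_\lambda(x').
$$
This kernel, and the multiplier which defines $W^+[\fm](x')$, are smooth
functions of $\mathbf c(x)$, of $\mathbf c(x')$ and of the mean of $\mathbf c$ on
the segment $[x,x']$. Expand them around $\mathbf c(x)$. The term of order zero
gives exactly $\lambda^\mez W^+[\omega\fm]$. The remainder of order two gives
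$O(\lambda^\mez\eps_\lambda^2\rho_\lambda)$. In the terms of order one, integrate
\eqref{ctrl} along the segment and freeze $\mathbf c_\nu$ at $x$. Since $x-x'$
contributes $1/\lambda$, we obtain terms (b) and (a).

Thus $(D_\lambda+i\cL_\lambda)W^+[\fm]=P^\circ\cN+O(\cB_\lambda^2\rho_\lambda)$.
Freezing the kernel again, we may replace $P^\circ\cN$ by
$(D_\lambda+i\cL_\lambda)\cN$. Set $w=(W^+[\fm]-\cN)\circ Y_\lambda^{-1}$. Then
\eqref{Pw} and \eqref{up} follow, using \eqref{calc} and \eqref{chg} for $w-w^0$.
If $n$ is supported in $32\le|\xi|\le128$, then \eqref{calc} gives
$$
W^+[n]=(nE_\lambda^{-1})(t,x,D/\lambda)\sum_\chi W^+[\fm]+O(\eps_\lambda\rho_\lambda).
$$
Together with \eqref{FW}, this proves \eqref{rec}.
\end{proof}

\section{A priori estimates}\label{S5}

\begin{prop}\label{apriori}
Given $M,h,a_*,m$, there are $T_0,L>0$ with the following property. Consider a
regular solution on $[0,T]$, $T\le T_0$. Assume that at $t=0$ it satisfies
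\eqref{depth}, $a\ge a_*$ and $\cE_\lambda\le c_\lambda$, for an envelope with
$1\le c_1\le M$. Then on $[0,T]$ it satisfies \eqref{depth} with $3h/4$,
$a\ge3a_*/4$ and $\cE_\lambda\le Lc_\lambda$.
\end{prop}

\subsection{The bootstrap}
We may add $\epsilon\lambda^{-d/2-\delta}$ to $c_\lambda$ and let $\epsilon\to0$
at the end. So we may assume the last condition in \eqref{H}. Fix $\kappa>0$,
small in terms of $d$ and $\delta-\delta_d$. Set
$$
I(\nu,\lambda)=\sup_{\mu\le\min(\nu,\lambda)}\int_0^T\!\!\int r_{\nu,\mu}^2|U_\lambda|^2\,dxdt,
\qquad
\fd_{\nu,\lambda}=\nu^{-\kappa}\Big(\nu^{-2\delta_d}+\min\Big(1,\frac\nu\lambda\Big)^\mez\Big).
$$
Assume on $[0,T]$ that \eqref{depth} holds with $h/2$, and that
\begin{equation}\label{boot}
\cE_\lambda\le Lc_\lambda,\qquad I(\nu,\lambda)\le\nu^{-\mez}\fd_{\nu,\lambda}c_\lambda^2
\qquad\text{for all }\nu,\lambda .
\end{equation}
We shall improve both bounds by a factor $2$. For a regular solution, the ratios
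of the two sides tend to $0$ at high frequencies, so their suprema are continuous
in $T$. The proposition will follow. The constants are chosen in the order
$\kappa,\mathcal K,\gamma,L,\nu_0,T_0$.

By Proposition~\ref{static} and the equations, the time derivatives of
$\eta,\psi,\Psi,B,p$ are bounded in $L^2$. By interpolation with their H\"older
bounds, $\eta$ and $p$ stay uniformly close to their initial values if $T_0$ is
small. This gives the claims on $h$ and $a$. It also provides a set $\mathcal K$
as in Section~\ref{S4} which does not depend on $L$.

For a function $f(t,x)$ put
$$
\nn f_\lambda=c_\lambda^{-1}\sup_\mu\Big(\int_0^T\!\!\int f^2\,k_\mu*\rho_\lambda^2\Big)^\mez .
$$
This controls $c_\lambda^{-1}\|f\rho_\lambda\|_{L^2}$. It can be computed in $x$ or
in $X$, up to constants. By Minkowski's inequality, \eqref{boot} and the
definition of an envelope, $\nn{r_{\nu,\mu}}_\lambda^2\les\nu^{-\mez}\fd_{\nu,\lambda}$.
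We also have the trivial bound $\nn{r_{\nu,\mu}}_\lambda^2\les T$. The sequence
$\nu^{-\mez}\fd_{\nu,\lambda}$ decreases geometrically and
$\nu^\mez\fd_{\nu,\lambda}$ increases geometrically. Moreover
$\cB_\nu\les1+\sum_{\mu\le\nu'}\nu'^{1/4}r_{\nu',\mu}$. It follows that, for all
$\nu$ and $\lambda$,
\begin{equation}\label{avg}
\nn{\eps_\nu}_\lambda^2\les\nu^{-\mez}\fd_{\nu,\lambda},\qquad
\nn{\cB_\nu}_\lambda^2\les T^\kappa .
\end{equation}
We write $\lea$ for an inequality which holds up to a factor $C\lambda^{C'\kappa}$,
where $C'$ depends only on $d$.

\subsection{Commutation with translations}
We work in the variable $X$, with one component $w$ of $w_{\lambda,\chi}$. Let
$\nu_0<\mu\le\lambda$ and $\alpha=\mu/\lambda$. For $\tau\in\xR^d$ write
$f^\tau=f(\cdot+\tau)$ and $f^*=f+f^\tau$. Bounds which depend on $\tau$ are
understood up to a power of $\langle\mu\tau\rangle$. Set
$$
\sigma_\nu=\Big(\frac\lambda\nu\Big)^\mez\min\Big(1,\frac\nu\mu\Big)\eps_\nu,\qquad
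\sigma=\sum_{\nu\le\lambda}\sigma_\nu,\qquad
\ell=\sum_{\nu\le\lambda}\nu^\mez\sigma_\nu,\qquad
\mathsf Z_\tau=\uZ_\mu-\uZ_\mu^\tau .
$$
Note that $\nu^\mez\eps_\nu\le\ell$ for $\nu\le\lambda$, and $\eps_\lambda\le\sigma$.
By \eqref{avg},
\begin{equation}\label{sl}
\nn\sigma_\lambda\nn\ell_\lambda\lea
\alpha^{-\mez}\lambda^\mez\big(\mu^{-\frac14-\delta_d}+\lambda^{-\frac14}\big)^2
\les\alpha^{-1}\mu^{-2\delta_d}+\alpha^{-\mez}.
\end{equation}

\begin{lemm}\label{transl}
There are functions $w_\tau$ such that
$$
|w_\tau|+\lambda^{-1}|\nabla_\tau w_\tau|\lea\rho_\lambda^\tau,\qquad
|w_\tau-(w^0)^\tau|\les\sigma^*\rho_\lambda^\tau,
$$
$$
|(P_\lambda-\mathsf Z_\tau\cdot\nabla_\tau)w_\tau|\lea
\big((\cB_\lambda^*)^2+\sigma^*\ell^*\big)\rho_\lambda^\tau .
$$
\end{lemm}

\begin{proof}
Call a term admissible if it obeys the last bound. We have
\begin{equation}\label{Pt}
P_\lambda w^\tau=(P_\lambda w)^\tau+(\uZ_\lambda-\uZ_\lambda^\tau)\cdot\nabla_\tau w^\tau
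+i(\cL_\lambda-\cL_\lambda^\tau)w^\tau ,
\end{equation}
where $\cL^\tau_\lambda$ has coefficients $\up_\lambda^\tau$. By \eqref{Z},
replacing $\uZ_\lambda-\uZ_\lambda^\tau$ by $\mathsf Z_\tau$ costs
$\sum_{\mu<\nu\le\lambda}\nu^\mez(\sigma_\nu^*)^2\rho_\lambda^\tau$, which is
admissible. The kernel of $\cL_\lambda-\cL_\lambda^\tau$ has mass $O(\ell^*)$. So
in the last term we may replace $w^\tau$ by $u=(w^0)^\tau$. By \eqref{Pt} and
\eqref{calc}, $u$ is a wave of sign $+$, and
\begin{equation}\label{Pu}
(D_\lambda+i\uo(\up_\lambda,D))u=\mathsf Z_\tau\cdot\nabla_\tau u+O(\ell^*\rho_\lambda^\tau)
+\text{admissible}.
\end{equation}

Expand $\uo^\circ$ in a rapidly convergent Fourier series in $\Xi$. It is enough
to treat one term $\Phi(\up_\lambda)n(\Xi)$. Decompose $\Phi(\up_\lambda)$ by
Lemma~\ref{transfer}. The remainders and the term $\Phi(\up_{\nu_0})$ contribute
$\sum_\nu\nu^\mez\eps_\nu^*\sigma_\nu^*\rho_\lambda^\tau$, which is admissible. We
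are left with terms
$$
\sum_{\nu_0<\nu\le\lambda}\nu^\mez Q(G_\nu,u),\qquad
G_\nu=(\lambda/\nu)^\mez(f_\nu-f_\nu^\tau),
$$
where the $f_\nu$ are standard waves.

Let $\sigma_{\le\nu}=\sum_{\nu'\le\nu}\sigma_{\nu'}$. Then $G_\nu$ is a wave of
size $\sigma_\nu^*$ and defect $\nu^\mez\eps_\nu^*\sigma_{\le\nu}^*$. For
$\nu\le\mu$ this holds because $1-e^{i\tau\cdot D}$ is a multiplier of size
$\nu/\mu$ at frequency $\nu$. For $\nu>\mu$, translate the equation of $f_\nu$ and
use
$$
\nu|\uZ_\nu-\uZ_\nu^\tau|+\nu^\mez|\up_\nu-\up_\nu^\tau|\les\nu\lambda^{-\mez}\sigma_{\le\nu}^* .
$$
Since $G_\nu$ may be large, we saturate it. Let $G_\nu'$ be the projection of
$G_\nu/\langle G_\nu\rangle$ on a slightly larger annulus. Then
$G'_\nu-G_\nu=O((\sigma_\nu^*)^2)$, so we may replace $G_\nu$ by $G'_\nu$. By the
chain rule and \eqref{calc}, $G_\nu'$ is a wave of size $\min(1,\sigma_\nu^*)$ and
defect $\nu^\mez(\eps_\nu^*+\sigma_\nu^*)\sigma_{\le\nu}^*\les\sigma^*\ell^*$. Also
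$\nabla_\tau G'_\nu=O((\lambda\nu)^\mez\eps_\nu^*)$.

With $\cN$ given by Lemma~\ref{NF}, set
$$
w_\tau=w^\tau-\sum_\nu\nu^\mez\cN(G'_\nu,u).
$$
There are $O(\log\lambda)$ terms, so the first two bounds hold. Apply
Lemma~\ref{NF}$(i)$ and \eqref{Pu}. Up to admissible terms,
$(P_\lambda-\mathsf Z_\tau\cdot\nabla_\tau)w_\tau$ equals
$$
\sum_\nu\nu^\mez\Big(\mathsf Z_\tau\cdot\cN(\nabla_\tau G'_\nu,u)
+\mathsf Z_\tau\cdot\cN(G'_\nu,\nabla_\tau u)-\cN(G'_\nu,\mathsf Z_\tau\cdot\nabla_\tau u)\Big).
$$
The first term is admissible because $\mathsf Z_\tau=O(\lambda^{-\mez}\sigma^*)$.
The difference of the other two is admissible because
$\nabla_X\mathsf Z_\tau=O((\cB_\lambda^*)^2)$.
\end{proof}

\subsection{Bilinear estimates}\label{S:bil}
We omit the index $\chi$.

\begin{prop}\label{bil}
If $\gamma$ is small in terms of $\kappa$ and $\mathcal K$, then for large $\nu$
and $\lambda$
\begin{gather}
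\|w_\lambda^0\|_{L^4_{t,X}}^4\lea\lambda^{d-\mez+2\delta_d}c_\lambda^4,\label{L4}\\
\int_0^T\!\!\int\big(k_\mu*|w_\nu^0|^2\big)|w_\lambda^0|^2\les\nu^{d-\mez+\kappa}c_\nu^2c_\lambda^2
\qquad(\mu\les\nu\le\gamma^2\lambda).\label{LH}
\end{gather}
\end{prop}

\begin{proof}
Steps 1 to 4 prove \eqref{L4}, and Step 5 proves \eqref{LH}.

\smallskip
\noindent\textsc{Step 1: an equation for pairs.}
Let $\xi_0$ be the center of the ball which supports $\chi$. Let $\chi_1$ be
supported in a ball of radius $\gamma$ with center $\xi_1$, where
$\mez\le|\xi_1|\le2$. Define the Schwartz function $\varkappa$ by
$\int\varkappa(\tau)e^{i\tau\cdot\xi}d\tau=\chi_1(\xi/\mu)$, and put
$$
F_0=\chi_1\Big(\frac{D_X+D_{X'}}\mu\Big)\big(w^0(X)\overline{w^0(X')}\big),\qquad
F=\int\varkappa(\tau)\,w_\tau(X)\overline{w_\tau(X')}\,d\tau .
$$
Let $\mathbf L=\cL_{\lambda,X}-\cL_{\lambda,X'}$ and
$\mathbf P=\partial_t+\uZ_\lambda(X)\cdot\nabla_X+\uZ_\lambda(X')\cdot\nabla_{X'}+i\mathbf L$.
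Use Lemma~\ref{transl} and integrate by parts in $\tau$. Up to the errors of that
lemma, $\mathbf PF$ equals
\begin{equation}\label{PF}
\int\Big(\varkappa\,\big(\mathsf Z_\tau(X)-\mathsf Z_\tau(X')\big)\cdot\nabla_\tau w_\tau(X)
-\cn_\tau\big(\varkappa\,\mathsf Z_\tau(X')\big)w_\tau(X)\Big)\overline{w_\tau(X')}\,d\tau .
\end{equation}
We have $\mu|\mathsf Z_\tau|+|\nabla_\tau\mathsf Z_\tau|\les\cB_\mu^2$. Let $z=X-X'$
and $(\gamma\mu)^{-1}\le R\le1$. For $|z|\le2R$, \eqref{Z} gives
$$
\lambda|\mathsf Z_\tau(X)-\mathsf Z_\tau(X')|\les
\alpha^{-1}\sum_{\nu\le\mu}\min(1,\nu R)\,\nu^\mez\big(\eps_\nu^2(X)+\eps_\nu^2(X')\big).
$$
In $|\mathbf PF||F|$, each coefficient depends on only one of the variables
$X,X'$. Integration in the other one gives $O(c_\lambda^2)$. The averages in $\tau$
are dominated by convolutions with $k_\mu$, which $\nn\cdot_\lambda$ allows. So
\eqref{avg} and \eqref{sl} give
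\begin{equation}\label{src}
\int_0^T\!\!\iint_{|z|\le2R}|\mathbf PF||F|\lea\mathfrak A\,c_\lambda^4,\qquad
\mathfrak A:=\alpha^{-1}R^{2\delta_d}+\alpha^{-\mez}+\frac{\alpha\lambda^{-\mez}}R .
\end{equation}
The last term of $\mathfrak A$ is needed only in the next step.

\smallskip
\noindent\textsc{Step 2: a Morawetz inequality.}
We claim that
\begin{equation}\label{mor}
\alpha\lambda^{-\mez}\int_0^T\!\!\iint\mu\langle\mu z\rangle^{-1}|F_0|^2\lea\mathfrak A\,c_\lambda^4 .
\end{equation}
Use the coordinates $(z,X')$, with dual variables $(\xi,\xi')$. With coefficients
frozen at a value $\mathbf p$, the symbol of $\mathbf L$ near the spectrum of $F_0$
is $\mathfrak w=\uo(\mathbf p,\xi)-\uo(\mathbf p,\xi-\xi')$. Define the relative
velocity
$$
\mathsf v(t,X)=\nabla_\xi\mathfrak w\big(\up_{\nu_0}(t,X),\lambda\xi_0,\mu\xi_1\big).
$$
The map $\nabla_\xi\uo$ is a diffeomorphism of $\xR^d\setminus0$. Hence
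$|\mathsf v|$ is comparable to $\mathsf v_0:=\alpha\lambda^{-\mez}$, with constants
$C_0$.

Let $\chi_2$ be equal to $1$ on the unit ball and supported in its double. Put
$$
q=\chi_2\Big(\frac zR\Big)\frac{\gamma\mu z\cdot\mathsf v}{|\mathsf v|}
\langle\gamma\mu z\rangle^{\kappa-1},\qquad
\varpi=\gamma\mu\langle\gamma\mu z\rangle^{\kappa-1}.
$$
Then $|q|\les\mu^\kappa$. At fixed $\mathsf v$ we have $|\nabla_zq|\le C\varpi$,
$|\nabla_z^2q|\le C\gamma\mu\varpi$ and
\begin{equation}\label{pos}
\mathsf v\cdot\nabla_zq\ge\kappa|\mathsf v|\varpi-C|\mathsf v|\mu^\kappa/R .
\end{equation}
The derivatives of $q$ which fall on $\mathsf v$ are $O(\mu^\kappa)$. They
contribute $O(\mu^\kappa c_\lambda^4)$ below, and we ignore them. With
$\mathcal C=i[\mathbf L,q]$ and $\mathbf Z=(\uZ_\lambda(X),\uZ_\lambda(X'))$,
\begin{equation}\label{id}
\frac d{dt}\iint q|F|^2=\langle\mathcal CF,F\rangle+\iint\cn(q\mathbf Z)|F|^2
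+2\RE\iint q\bar F\,\mathbf PF .
\end{equation}
By \eqref{Z},
$|\uZ_\lambda(X)-\uZ_\lambda(X')|\les|z|(\cB_\lambda^2(X)+\cB_\lambda^2(X'))$. Also
$|z||\nabla_zq|\les\mu^\kappa$. So the time integrals of the last two terms are
$\lea\mathfrak Ac_\lambda^4$.

To compute $\mathcal CF_0$ at a point $(X,X')$, freeze both parts of $\mathbf L$ at
$\mathbf p=\up_\lambda(X)$ and expand $q$ to first order in $z$. We get
$$
\mathcal CF_0=(\mathsf v\cdot\nabla_zq)F_0+\mathcal R_1+\mathcal R_2,
$$
where $\mathcal R_2$ is the freezing error. The term $\mathcal R_1$ is the sum of
$\nabla_zq\cdot(\nabla_\xi\mathfrak w(D)-\mathsf v)F_0$ and of the Taylor remainder.

The function $\nabla_\xi\mathfrak w/\mathsf v_0$ is smooth in
$(\mathbf p,\xi/\lambda,\xi'/\mu)$, uniformly in $\alpha$. If $\nu_0$ is large,
$|\up_\lambda-\up_{\nu_0}|\le\gamma$. So $\nabla_\xi\mathfrak w(D)-\mathsf v$ acts
on $F_0$ by a kernel of mass at most $C_0\gamma\mathsf v_0$, which decays rapidly
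for $|z|\ge(\gamma\lambda)^{-1}$. Multiplication by a function of $z$ preserves
$\xi'$, so in the Taylor remainder we may cut off the symbol to $|\xi'|\le4\mu$.
It then has size $\lambda\mathsf v_0$. The remainder is therefore bounded by
$C_0\mathsf v_0\lambda^{-1}\gamma\mu\varpi$ times an average of $|F_0|$. The weight
$\varpi$ varies slowly at the scale of these averages. Consequently
$$
\|\varpi^{-\mez}\mathcal R_1\|_{L^2}\le C_0\gamma\mathsf v_0\|\varpi^\mez F_0\|_{L^2},
$$
with $C_0$ independent of $\gamma$.

The error $\mathcal R_2$ is bounded by an average of
$\rho_\lambda^\tau(X)\rho_\lambda^\tau(X')$ over $|\tau|\les1/\mu$, with rapidly
decaying tails, times
$$
\lambda^{-\mez}\varpi\sum_{\nu\le\lambda}\min\Big(1,\frac\nu\mu\langle\mu z\rangle\Big)
\big(\eps_\nu(X)+\eps_\nu(X')\big).
$$
The square of this coefficient, divided by $\mathsf v_0\varpi$, is
$$
\lea\lambda^\mez\sum_{\nu\le\lambda}\min\Big(1,\frac\nu\mu\Big)\big(\eps_\nu^2(X)+\eps_\nu^2(X')\big)
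\le(\sigma\ell)(X)+(\sigma\ell)(X').
$$
By \eqref{sl},
$\mathsf v_0^{-1}\int_0^T\|\varpi^{-\mez}\mathcal R_2\|_{L^2}^2\,dt\lea\mathfrak Ac_\lambda^4$.

Finally let $F_1=F-F_0$. Both $|\langle\mathcal CF_1,F_1\rangle|$ and
$\mathsf v_0\|\varpi^\mez F_1\|_{L^2}^2$ are $O(\mu\lambda^{-\mez}\|F_1\|_{L^2}^2)$.
We have $\mu\lambda^{-\mez}\sigma\le\sum_{\nu\le\lambda}\nu^\mez\eps_\nu\lea\ell$. So
by Lemma~\ref{transl} and \eqref{sl}, the time integrals of these two quantities
are $\lea\mathfrak Ac_\lambda^4$.

Since $\mathcal C$ is symmetric,
$\langle\mathcal CF,F\rangle=\RE\langle\mathcal CF_0,F_0+2F_1\rangle+\langle\mathcal CF_1,F_1\rangle$.
Choose $\gamma$ so small that $\mathcal R_1$ is absorbed by the positive term in
\eqref{pos}. Apply the Cauchy--Schwarz inequality to the other terms, and
integrate \eqref{id} in time. This gives \eqref{mor}.

\smallskip
\noindent\textsc{Step 3: choice of $R$.}
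Let $\alpha_*=\lambda^{\delta_d-\frac14}$. For $\alpha_*\le\alpha\le1$ take
$R=\gamma^{-1}\alpha\lambda^{-\mez-2\delta_d}$. Then $(\gamma\mu)^{-1}\le R\le1$
for large $\lambda$. We claim that
\begin{equation}\label{A}
\alpha^{d-2}\mathfrak A\les\lambda^{2\delta_d}.
\end{equation}
For $d\ge3$ this holds because $\mathfrak A\les\alpha^{-1}$. For $d=2$ the worst
case is $\alpha=\alpha_*$. The three terms of $\mathfrak A$ are then powers of
$\lambda$ with exponents
$$
\frac14-\delta_2-2\delta_2\Big(\frac34+\delta_2\Big),\qquad
\frac18-\frac{\delta_2}2,\qquad2\delta_2 .
$$
The first equals $2\delta_2$, since $8\delta_2^2+18\delta_2=1$. The second is less
than $2\delta_2$, since $\delta_2>1/20$.

\smallskip
\noindent\textsc{Step 4: the $L^4$ norm.}
Let $u=w^0$, $\varrho=|u|^2$ and $f=u(X)\overline{u(X')}$. Let
$f_\mu=\Delta_\mu(D_X+D_{X'})f$, and let $f^\tau$ be the translate of $f$ in both
variables. Expanding the squares gives
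$$
|f^\tau-f|^2=|u^\tau(X)u(X')-u(X)u^\tau(X')|^2
+(\varrho^\tau-\varrho)(X)\,(\varrho^\tau-\varrho)(X').
$$
Integrate against $\mathsf g_\nu=\nu^de^{-\nu^2|z|^2}$, whose Fourier transform is
positive. Take for $\tau$ the coordinate vectors divided by $\nu$. By Plancherel's
formula,
$$
\|\Delta_\nu\varrho\|_{L^2}^2\les\sum_\tau\iint\mathsf g_\nu|f^\tau-f|^2
\les\lambda^{-2\kappa}\iint\mathsf g_\nu|f|^2+\sum_{\mu\ge\nu\lambda^{-\kappa}}\iint\mathsf g_\nu|f_\mu|^2 .
$$
The first term on the right is $O(\lambda^{-2\kappa}\|\varrho\|_{L^2}^2)$. In the
second, $\mathsf g_\nu\lea\mu^d\langle\mu z\rangle^{-1}$. Only $\nu,\mu\le\lambda$
occur. Sum over $\nu\ge\alpha_*\lambda^{1+\kappa}$, and absorb the first term on the
left. For the lower frequencies use Bernstein's inequality and
$\|\varrho\|_{L^1}\les c_\lambda^2$. Each $f_\mu$ is a sum of $O(1)$ functions
$F_0$. So \eqref{mor} gives
$$
\|u\|_{L^4_{t,X}}^4\lea\lambda^{d-\mez}c_\lambda^4
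\Big(\alpha_*^d\lambda^\mez+\max_{\alpha_*\le\alpha\le1}\alpha^{d-2}\mathfrak A\Big).
$$
With \eqref{A}, this is \eqref{L4}.

\smallskip
\noindent\textsc{Step 5: separated frequencies.}
No translation is needed here. Repeat Step~2 with
$$
F=w_\nu(X)\overline{w_\lambda(X')},\qquad F_0=w^0_\nu(X)\overline{w_\lambda(X')},\qquad
\mathsf v=\nabla_\xi\uo(\up_{\nu_0},\nu\xi_0),\qquad\mathsf v_0=\nu^{-\mez},
$$
using $P_\nu$ in the variable $X$. In $q$ and $\varpi$ take $R=1$ and replace $\mu$
by $\nu$. By \eqref{Z},
$$
|\uZ_\nu(X)-\uZ_\lambda(X')|\les(|z|+\nu^{-1})\big(\cB_\nu^2(X)+\cB_\lambda^2(X')\big).
$$
So by \eqref{Pw} and \eqref{avg}, the last two terms of \eqref{id} contribute
$O(\nu^\kappa c_\nu^2c_\lambda^2)$.

The commutator $[\cL_{\lambda,X'},q]$ has a kernel of mass at most
$C_0\lambda^{-\mez}\varpi\le C_0\gamma\mathsf v_0\varpi$, and we include it in
$\mathcal R_1$. The commutator $[\cL_{\nu,X},q]$ is expanded as before. Its
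freezing error is $O(\mathsf v_0\varpi\,(\eps_\nu\rho_\nu)(X)\rho_\lambda(X'))$, and
$F_1=O((\eps_\nu\rho_\nu)(X)\rho_\lambda(X'))$. Since
$\mathsf v_0\varpi\eps_\nu^2\le\cB_\nu^2$, both contribute $O(c_\nu^2c_\lambda^2)$.
Hence
$$
\nu^{-\mez}\int_0^T\!\!\iint\nu\langle\nu z\rangle^{-1}|F_0|^2\les\nu^\kappa c_\nu^2c_\lambda^2 .
$$
Now $k_\mu(z)\les\nu^d\langle\nu z\rangle^{-1}$ for $\mu\les\nu$, and $w^0_\lambda$
is an average of $w_\lambda$ at scale $1/\lambda$. This proves \eqref{LH}.
\end{proof}

\subsection{Proof of Proposition~\ref{apriori}}
We first improve the energy bound. The operator $\cL_\lambda$ is symmetric and
$\cn\uZ_\lambda=O(\cB_\lambda^2)$. So \eqref{Pw} and \eqref{avg} give
$$
\|w(t)\|_{L^2}^2\le\|w(0)\|_{L^2}^2+O(T^\kappa c_\lambda^2).
$$
By \eqref{up} at $t=0$ and \eqref{rec},
$$
\cE_{64\lambda}(t)\le\big(C_0+O(\lambda^{-\delta}+T^{\kappa/2})\big)c_{64\lambda},
$$
with $C_0$ independent of $L$. Take $L=4C_0+4$. Then $\cE_\lambda\le Lc_\lambda/2$
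above some frequency $\lambda_1$, if $T_0$ is small. Below $\lambda_1$ the same
bound holds for small $T_0$, because
$\cE_\lambda(t)\le c_\lambda+O(T\lambda^\mez)$ and $c_\lambda\ge\lambda^{-m}$.

We turn to $I$. Let $\nu$ and $\lambda$ be large, and insert \eqref{rec} in both
factors of $I(64\nu,64\lambda)$. The terms which contain an error of \eqref{rec}
are bounded by a multiple of
$$
\min(\nu,\lambda)^{-2\delta}\nn{\eps_\nu}_\lambda^2c_\lambda^2
\les\min(\nu,\lambda)^{-2\delta}\nu^{-\mez}\fd_{\nu,\lambda}c_\lambda^2 .
$$
For the main term use \eqref{LH} if $\nu\le\gamma^2\lambda$, the same estimate with
$\nu$ and $\lambda$ exchanged if $\lambda\le\gamma^2\nu$, and \eqref{L4} otherwise.
Since $c_\nu\le M\nu^{-\frac d2-\delta}$, we obtain in all cases the bound
$$
\nu^{-\mez-2(\delta-\delta_d)+C'\kappa}c_\lambda^2\quad\text{if }\nu\sim\lambda,\qquad
\nu^{-\mez-2\delta+\kappa}c_\lambda^2\quad\text{otherwise}.
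$$
For $\kappa$ small, both are $O(\nu^{-\kappa}\nu^{-\mez}\fd_{\nu,\lambda}c_\lambda^2)$.
So the second bound in \eqref{boot} is improved when $\min(\nu,\lambda)$ exceeds
some $\lambda_1$. In the remaining case, \eqref{H2} gives
$$
I(\nu,\lambda)\les T\min(\nu,\lambda)^d\nu^{-d-2\delta}c_\lambda^2
\les T\lambda_1^{1/2}\,\nu^{-\mez}\fd_{\nu,\lambda}c_\lambda^2,
$$
and we take $T_0$ small. This completes the proof.\qed

\section{Contraction and well-posedness of the Cauchy problem}\label{S6}

\subsection{The space of data}
The condition $v\in H^s$ is a nonlinear constraint on $(\eta,\psi)$. We straighten
it with the good unknown of Alinhac, as in~\cite{AM}. For a large dyadic
$\lambda_0$ put
$$
\mathsf T_f\eta=\sum_{\lambda>\lambda_0}S_{\lambda/8}f\,\Delta_\lambda\eta,\qquad
u=\psi-\mathsf T_B\eta .
$$

\begin{lemm}\label{chart}
Let $\mathcal V$ be a ball of $H^{s+\mez}$ on which \eqref{depth} holds uniformly.
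If $\lambda_0$ is large, the map $(\eta,\psi)\mapsto(\eta,u)$ is a homeomorphism
from $\{(\eta,\psi)\in\cX^s:\eta\in\mathcal V\}$ onto $\mathcal V\times H^{s+1}$.
This map and its inverse preserve bounded sets and smooth pairs. Along a segment of
smooth pairs $(\eta,u)$ in a bounded set, the derivatives with respect to the
parameter satisfy
\begin{equation}\label{path}
\|\psi'\|_{H^s}\les\|\eta'\|_{H^s}+\|u'\|_{H^s}.
\end{equation}
\end{lemm}

\begin{proof}
Since $\nabla\psi=V+B\zeta$, Bony's decomposition gives
\begin{equation}\label{gradu}
\nabla u=V+T_\zeta B+\mathcal R(\eta,B).
\end{equation}
The bilinear map $\mathcal R$ is bounded from $H^{s+\mez}\times H^r$ to
$H^{r+\delta}$ for $s-\mez\le r\le s$. So the direct map is well defined and
Lipschitz on bounded sets.

Conversely, let $(\eta,u)$ be given. For $s\le r\le s+\mez-\delta$, the Sobolev
embedding and (F1) give
$$
\|\mathsf T_B\eta\|_{H^r}\les\lambda_0^{-\delta}\|B\|_{H^{r-1}}\les\lambda_0^{-\delta}\|\psi\|_{H^r}.
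$$
So the linear equation $\psi=u+\mathsf T_B\eta$ has a unique solution in these
spaces. Then $B$ is bounded, hence $\psi\in H^{s+\mez}$ and $v\in H^{s-\mez}$. If
$(\eta,u)$ is smooth, so is $\psi$.

Consider smooth pairs, and take the divergence of \eqref{gradu}. Let
$\mathsf q=i\zeta\cdot\xi-\Lambda$, which is an elliptic symbol. If $B$ is bounded
in $H^r$, with $s-\mez\le r\le s$, then (F1) shows that $T_{\mathsf q}B-\Delta u$ is
bounded in $H^{r-1+\delta}$. By symbolic calculus, $B-T_{1/\mathsf q}\Delta u$ is
bounded in $H^{r+\delta}$. After finitely many steps, $v$ is bounded in $H^s$ and
\begin{equation}\label{gain}
B-T_{1/\mathsf q}\Delta u\quad\text{is bounded in }H^{s+\delta}.
\end{equation}
By (F1) and (F3), $\|B'\|_{H^{s-1}}\les\|\eta'\|_{H^s}+C_1\|\psi'\|_{H^s}$, where the
coefficient of $\|\psi'\|_{H^s}$ depends only on $\mathcal V$. Inserting this in
$\psi'=u'+\mathsf T_B\eta'+\mathsf T_{B'}\eta$ gives \eqref{path}.

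Now let smooth pairs $(\eta_n,u_n)$ converge to $(\eta,u)$. By \eqref{path},
$\psi_n$ converges in $H^s$. By (F1), its limit is $\psi$, and $B_n\to B$ in
$H^{-\mez}$. By \eqref{gain} and interpolation, $B_n\to B$ in $H^s$. Then
$V_n\to V$ in $H^s$ by \eqref{gradu}, and $\psi_n=u_n+\mathsf T_{B_n}\eta_n\to\psi$
in $H^{s+\mez}$. So the inverse map takes its values in $\cX^s$. It is continuous,
by a diagonal argument.
\end{proof}

In particular smooth pairs are dense in $\cX^s$. By \eqref{defa} and (F1), $a-g$
depends continuously on $(\eta,\psi)\in\cX^s$ with values in $H^{-\mez}$. By the
remark after Proposition~\ref{static} and by density, $a$ is locally bounded in
$C^\delta$. So $a$ is continuous from $\cX^s$ to $L^\infty$.

\subsection{Proof of Theorem~\ref{main}}
Let $\mathcal U$ be the neighborhood of $(\eta_0,\psi_0)$ which corresponds to a
small ball in Lemma~\ref{chart}. On $\mathcal U$ we may assume \eqref{depth} with
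$3h/4$, $a\ge3a_*/4$, and that the norm exceeds that of $(\eta_0,\psi_0)$ by at
most $1$.

\smallskip
\noindent\textsc{Step 1: uniform bounds.}
Take a smooth datum in $\mathcal U$, and $(\theta,\varphi)=0$. The sequence
\begin{equation}\label{env}
c_\lambda=\lambda^{-m}+\sup_\nu\min\Big(\Big(\frac\nu\lambda\Big)^{\frac d2+\delta},
\Big(\frac\nu\lambda\Big)^m\Big)\cE_\nu(0)
\end{equation}
is an envelope, and $c_1$ is bounded in terms of the norm in $\cX^s$. For
$s\le r\le m$, the sum $\sum\lambda^{2r-1}c_\lambda^2$ is bounded in terms of the
norm in $\cX^r$. Choose $m=\max(s,d+10)$. Proposition~\ref{apriori} bounds the
solution in $\cX^m$ as long as it exists, up to a time $T$ which depends only on
the norm in $\cX^s$, $h$ and $a_*$. Here we use $\nabla\psi=V+B\zeta$ to bound
$\psi$. By (F2) the solution exists on $[0,T]$. It satisfies the lower bounds in
(1).

For any larger $m$, and the corresponding envelope \eqref{env}, we still have
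\begin{equation}\label{prop}
\cE_\lambda(t)\le C_mc_\lambda\qquad\text{on }[0,T].
\end{equation}
Indeed, we know that $\cE_\lambda\le C\lambda^{-d/2-\delta}$ on $[0,T]$. So we can
apply Proposition~\ref{apriori} on successive intervals of equal length, with the
envelopes $\min(L^jc_\lambda,C\lambda^{-d/2-\delta})$.

\smallskip
\noindent\textsc{Step 2: contraction.}
Join two smooth data of $\mathcal U$ by a segment in the variables $(\eta,u)$. Let
$\mathsf d$ be their distance in $\cX^s$. By (F2), the solutions form a Lipschitz
curve in the Hilbert space $L^2(0,T;H^{d+9})$. This curve is differentiable almost
everywhere. By (F3), its derivative gives a solution $(\theta,\varphi)$ of
\eqref{lin}, which is continuous in time with values in $H^{d+5}$. By \eqref{path},
$\|(\theta,\varphi)(0)\|_{H^s}\les\mathsf d$.

Apply Proposition~\ref{apriori} to $(\eta,\psi)$ and to this solution divided by its
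initial $H^s$ norm, with the envelope $C\lambda^{-d/2-\delta}$. After decreasing $T$
once, we get $\|(\theta,\varphi)(t)\|_{L^2}\les\mathsf d$ on $[0,T]$. Integration
along the segment gives
\begin{equation}\label{contr}
\sup_{[0,T]}\|(\eta^1-\eta^2,\psi^1-\psi^2)\|_{L^2}\les\mathsf d .
\end{equation}

\smallskip
\noindent\textsc{Step 3: passage to the limit.}
Let $r\ge s$, and let smooth data converge in $\cX^r$ to a point of $\mathcal U$.
Take $m\ge r$. The sequences $(\lambda^{r-\mez}c_\lambda)$ given by \eqref{env}
converge in $\ell^2$. By \eqref{prop}, the high frequency tails of $(\eta,v)$ in
$H^{r+\mez}\times H^r$ are small, uniformly in time and along the sequence. By
\eqref{contr}, interpolation and (F1), the solutions $(\eta,\psi,v)$ form a Cauchy
sequence in $C^0([0,T];L^2)$. Hence they form a Cauchy sequence in
$C^0([0,T];\cX^r)$.

With $r=s$, this shows that the solution map extends continuously from smooth data
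to $\mathcal U$. The limits solve \eqref{WW} by (F1), and they satisfy (1).
Property (3) follows from \eqref{contr}, and the case $r>s$ gives (2). Finally, any
map satisfying (1) and (2) agrees with ours on smooth data, by (F2). If it is
continuous, it agrees with ours on $\mathcal U$.\qed

\end{document}
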